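\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pj}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\td}{td}

\begin{document}
\title{Smooth foliations on simply connected projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth foliations on simply connected projective surfaces are fibrations, and Touzet conjectured that smooth foliations on rationally connected manifolds are algebraically integrable. We show that simple connectedness does not force algebraic integrability in any dimension greater than two. Our examples include a smooth foliation with Zariski dense leaves on a Calabi--Yau threefold, smooth foliations without compact leaves, and a smooth foliation with non-algebraic leaves on a simply connected manifold with $\CH_0=\Z$.
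\end{abstract}

\maketitle

\section{Introduction}

In \cite{FMP}, Fazoli, Melo and Pereira determined which smooth foliations on compact complex surfaces are transversely projective. Their analysis turns on what happens around a multiple fiber. There the monodromy acts freely on a nearby fiber, so its Lefschetz number vanishes, and a turbulent foliation is the quotient of one defined by an invariant closed $1$-form $\alpha+dz$. We use similar quotients of turbulent foliations for a different problem: \emph{is every smooth foliation on a simply connected projective manifold algebraically integrable?}

For surfaces the answer is positive, by Brunella's classification \cite{Bru}. In higher dimension, Touzet conjectured a positive answer for rationally connected manifolds, see \cite[Conjecture 1.1]{Dru}. The conjecture is known for rational homogeneous spaces \cite{Ghy,LBP}, for weak Fano manifolds \cite{Dru}, and in codimension one on threefolds with nef anticanonical bundle \cite{Fig}. The question above is its topological counterpart, although we have not found it stated in print. The smooth foliations with a non-compact leaf on projective manifolds that we know from the literature come from linear foliations on tori, suspensions, locally homogeneous foliations, and the turbulent foliations of Ghys \cite{Ghy} and Lo Bianco--Pereira \cite{LBP}. All of them live on manifolds with infinite fundamental group.

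An automorphism of an elliptic curve with Lefschetz number zero is a translation. On an abelian variety of larger dimension, an automorphism with Lefschetz number zero still fixes a direction, but it can also have fixed points. In our examples the fixed direction keeps a turbulent foliation smooth on a resolution of the quotient, while the fixed points kill the fundamental group. In Section \ref{S:dense} this gives a negative answer to the question, with Zariski dense leaves, for every dimension of the leaves and every codimension $q\ge2$. For $q\ge3$ no leaf is compact, see Theorem \ref{T:dense}.

The smallest example lives on a Calabi--Yau threefold. Theorem \ref{T:CY} shows that Calabi--Yau manifolds with a smooth foliation by curves exist exactly in odd dimensions. The same construction lifts an arbitrary singular foliation by curves to a smooth one without changing the fundamental group, see Proposition \ref{P:lift}.

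Besides being simply connected, a rationally connected manifold has $\CH_0=\Z$ and no holomorphic forms of positive degree. Theorem \ref{T:CH} shows that these properties together still do not imply algebraic integrability. We do not settle Touzet's conjecture itself. We only add to it, in Proposition \ref{P:nef}, the case of foliations by curves in dimension at most four when the anticanonical bundle is nef.

\section{Smooth foliations on finite quotients}

\subsection{Foliations}
A smooth foliation $\F$ on a projective manifold $X$ is an involutive subbundle $T_\F\subset T_X$. We write $N_\F=T_X/T_\F$ and $K_\F=\det T_\F^*$. A smooth foliation by curves thus amounts to a line bundle $K$ and a nowhere vanishing section of $K\otimes T_X$.

A leaf of a smooth foliation is algebraic if and only if it is compact. The foliation is \emph{algebraically integrable} if its general leaf is algebraic. Every leaf is then compact, as one sees by taking limits in the Chow variety. A single non-compact leaf therefore rules out algebraic integrability.

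We use Bott's vanishing theorem \cite{Bott} in the following form. If $\F$ is a smooth foliation by curves and $\dim X=n$, then every homogeneous polynomial of degree $n$ in the Chern classes of $N_\F$ vanishes.

Throughout, $E=\C/\Lambda$ is a fixed elliptic curve.

\subsection{Turbulent foliations}\label{SS:turb}
Let $Y$ be a projective manifold, $K$ a line bundle on $Y$, and $A$ an abelian variety with Lie algebra $V$. A nowhere vanishing section of $K\otimes(T_Y\oplus V)$ defines a smooth foliation by curves on $Y\times A$, invariant under translations. Its component in $K\otimes T_Y$ may have zeros, and over them the leaves are linear. This is the construction of \cite[Example 1.1]{LBP}.

We will divide $Y\times A$ by a finite group acting on $A$ by group automorphisms. The holomorphic Lefschetz number $L(g,A)$ of such an automorphism is the complex conjugate of $\det(1-g|V)$. It vanishes exactly when $g$ fixes a non-zero vector of $V$.

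\subsection{Descent}
Let a finite group $G$ act faithfully on a projective manifold $Z$. We call a resolution of singularities $\pi:X\to Z/G$ \emph{good} if $X$ is projective and every vector field on a Zariski open subset of $Z/G$ lifts to its preimage. Good resolutions exist: the functorial resolution is one \cite[Corollary 4.7]{GKK}.

\begin{lemma}\label{L:descent}
Let $\G$ be a $G$-invariant smooth foliation by curves on $Z$. Assume that for every $z\in Z$ the stabilizer $G_z$ acts trivially on the line $T_\G(z)$. Then the foliation $\F$ induced by $\G$ on a good resolution $X$ of $Z/G$ is smooth. If $\F$ has a compact leaf, so does $\G$.
\end{lemma}

\begin{proof}
Fix $z\in Z$ and an invariant affine open set $U$ containing it. By assumption, $T_\G$ has an invariant nowhere vanishing section over the orbit $Gz$. Extend it to $U$ and average over $G$. After shrinking $U$ we obtain an invariant vector field $w$ generating $T_\G$ on $U$. Next choose a regular function $t$ on $U$ with $w(t)=1$ at the points of $Gz$. After averaging, $t$ is invariant.

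The field $w$ is a derivation of $\Oo(U)^G$, so it lifts to a vector field $\tilde w$ on $\pi^{-1}(U/G)$. The function
\[
\tilde w(t\circ\pi)=w(t)\circ\pi
\]
equals $1$ on the fiber of $\pi$ over the image of $z$. Hence $\tilde w$ has no zero on this fiber, and $\F$ is smooth.

The same identity shows that $\pi$ contracts no leaf. The image of a compact leaf is thus a complete curve in $Z/G$ whose ideal is stable under the derivations $w$. Its preimage in $Z$ is a complete $\G$-invariant curve, that is, a union of compact leaves.
\end{proof}

The rational map $Z\dashrightarrow X$ is generically finite. So $\F$ is algebraically integrable if and only if $\G$ is, and the general leaf of $\F$ is Zariski dense if the general leaf of $\G$ is.

\subsection{Fundamental group}

\begin{lemma}\label{L:pi1}
Let $\Gamma$ be the group of all lifts of elements of $G$ to the universal covering of $Z$. If $\Gamma$ is generated by elements having a fixed point, then every resolution of $Z/G$ is simply connected.
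\end{lemma}

\begin{proof}
By Armstrong's theorem \cite{Arm}, $\pi_1(Z/G)$ is the quotient of $\Gamma$ by the subgroup generated by the elements having a fixed point. Resolving quotient singularities does not change the fundamental group \cite[Theorem 7.8]{Kol}.
\end{proof}

\section{Foliations with Zariski dense leaves}\label{S:dense}

\begin{thm}\label{T:dense}
For all $r\ge1$ and $q\ge2$ there is a simply connected projective manifold carrying a smooth foliation of dimension $r$ and codimension $q$ whose general leaf is Zariski dense. If $q\ge3$, the foliation can be chosen without compact leaves.
\end{thm}

\subsection{The closed $1$-forms}
Choose $2q$ distinct complex numbers $a_1,b_1,\dots,a_q,b_q$. Let $C$ be the smooth projective curve with function field $\C(x,w_1,\dots,w_q)$, where
\[
w_i^2=\frac{x-a_i}{x-b_i}.
\]
It is a Galois covering of $\Pj^1$ with group $G=(\Z/2)^q$, whose generator $g_j$ changes the sign of $w_j$ only. Let $S_j\subset C$ be the set of points above $a_j$ and $b_j$, and let $S=\bigcup S_j$. The points of $S_j$ have stabilizer $\langle g_j\rangle$, and $G$ acts freely on $C\setminus S$.

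Let $Z=C\times E^q$, where $g_j$ acts on $E^q$ by changing the sign of the coordinate $z_j$. For $\lambda\in(\C^*)^q$ set
\[
\alpha_i=\lambda_i\,w_i\sum_{j\ne i}\frac{dw_j}{w_j},\qquad \omega_i=dz_i-\alpha_i .
\]
Then $g_i^*\omega_i=-\omega_i$ and $g_j^*\omega_i=\omega_i$ for $j\ne i$. The closed forms $\omega_1,\dots,\omega_q$ therefore define a $G$-invariant foliation by curves $\G$ on $Z$.

The form $dw_j/w_j$ is the pull-back of a form on $\Pj^1$ with poles only at $a_j$ and $b_j$. It has simple poles with residues $\pm1$ on $S_j$, and it vanishes on $S_i$ for $i\neq j$. The poles of $w_i$ are simple and lie in $S_i$. It follows that $\alpha_i$ is holomorphic outside $\bigcup_{j\ne i}S_j$, and that at $p\in S_j$ with $j\ne i$ it has a simple pole with
\begin{equation}\label{E:res}
\Res_p\alpha_i=\pm\lambda_iw_i(p)\ne0 .
\end{equation}

\subsection{Proof of Theorem \ref{T:dense}}
It suffices to treat $r=1$, since we can then pull the foliation back to the product with $\Pj^{r-1}$. Let $X$ be a good resolution of $Z/G$.

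\smallskip\noindent\emph{Smoothness.}
Over $C\setminus S$ the foliation $\G$ is smooth and the stabilizers are trivial. Let $u$ be a local coordinate centered at $p\in S_j$. Near $\{p\}\times E^q$, the foliation is generated by the holomorphic vector field $u\partial_u+\sum_i\alpha_i(u\partial_u)\,\partial_{z_i}$. On this fiber it equals
\begin{equation}\label{E:dir}
\sum_{i\ne j}(\Res_p\alpha_i)\,\partial_{z_i}.
\end{equation}
This vector is non-zero because $q\ge2$, and it is fixed by $g_j$. By Lemma \ref{L:descent}, $\G$ induces a smooth foliation on $X$.

\smallskip\noindent\emph{Simple connectedness.}
The group $\Gamma$ of Lemma \ref{L:pi1} is $\Lambda^q\rtimes\Pi$, where $\Pi$ is the group of lifts of $G$ to the universal covering of $C$. Since $C/G=\Pj^1$, the group $\Pi$ is generated by elements $\gamma$ fixing a point $\tilde p$ above $S$, and such an element also fixes $(\tilde p,0)$. Suppose $\gamma$ lifts $g_j$. Its composition with the translation by $\ell\in\Lambda$ in the $j$-th coordinate again has a fixed point, with $z_j=\ell/2$. These elements generate $\Gamma$, so $X$ is simply connected.

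\smallskip\noindent\emph{The leaves.}
Take $\lambda$ very general. Let $\mathcal L$ be a leaf of $\G$ not contained in $S\times E^q$. It is the graph of a multivalued primitive of $\alpha=(\alpha_1,\dots,\alpha_q)$ over $C\setminus S$, so it is invariant under translation by every period of $\alpha$.

Fix $i$, and take $p\in S_j$ with $j\ne i$. The residues of $\alpha$ at $p$ and at $g_ip$ differ only in the sign of the $i$-th entry. By \eqref{E:res}, $\mathcal L$ is invariant under translation by $4\pi\sqrt{-1}\,\lambda_iw_i(p)$ in the $i$-th factor, and this point of $E$ has infinite order. The Zariski closure of $\mathcal L$ is thus invariant under all of $E^q$. It dominates $C$, so it equals $Z$.

The remaining leaves are linear, with one of the finitely many directions \eqref{E:dir}. If $q\ge3$, each of these vectors has at least two non-zero entries, so its direction varies with $\lambda$. Only countably many directions in $E^q$ are tangent to elliptic curves. Hence $\G$ has no compact leaf, and by Lemma \ref{L:descent} neither does the foliation on $X$. \qed

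\medskip
By a \emph{Calabi--Yau manifold} we mean a simply connected projective manifold $X$ of dimension at least two with trivial canonical bundle and $H^i(X,\Oo_X)=0$ for $0<i<\dim X$.

\begin{example}[A Calabi--Yau threefold]
For $q=2$ the curve $C$ has genus one. Each $g_j$ changes the sign both of its holomorphic $1$-form and of $dz_j$, so $G$ preserves the holomorphic $3$-form of $Z$. The quotient has transversal $A_1$ singularities along disjoint smooth curves, and blowing them up gives a good crepant resolution. This is a Calabi--Yau threefold with a smooth foliation whose general leaf is Zariski dense.
\end{example}

\section{Foliations on Calabi--Yau manifolds}

In Section \ref{S:dense}, the elliptic factors of the fibers never degenerate all at once. The same happens for Schoen's fiber products of rational elliptic surfaces \cite{Sch}, which are the case $n=1$, $k=2$ of the manifolds below.

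\subsection{Fiber products of families of cubics}
Let $n,k\geq 1$, and let $F_1,\dots,F_k$ be general forms of bidegree $(1,3)$ on $\Pj^n\times\Pj^2$. Set
\[
X_{n,k}=\{(b,p_1,\dots,p_k)\in\Pj^n\times(\Pj^2)^k \;:\; F_i(b,p_i)=0\text{ for all }i\},
\]
and let $f:X_{n,k}\to\Pj^n$ be the projection. By Bertini's theorem $X_{n,k}$ is smooth of dimension $n+k$. It is connected because the fibers of $f$ are.

\begin{lemma}\label{L:fiber}
The manifold $X=X_{n,k}$ is simply connected. There are sections $v_1,\dots,v_k$ of $f^*\Oo(1)\otimes T_X$, with $v_i$ tangent to the $i$-th plane, of which at most $n$ vanish at any given point and none vanishes on a smooth fiber of dimension $k$.
\end{lemma}

\begin{proof}
The differential of $F_i$ with respect to $p_i$ is a section on $X$ of $f^*\Oo(1)\otimes\Omega^1_{\Pj^2}(3)$. The isomorphism $\Omega^1_{\Pj^2}(3)\simeq T_{\Pj^2}$ turns it into a twisted vector field $v_i$. In affine coordinates on the $i$-th plane,
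\[
v_i=\frac{\partial F_i}{\partial y}\partial_x-\frac{\partial F_i}{\partial x}\partial_y .
\]
It is tangent to $X$. It can vanish only over the hypersurface $\Delta_i\subset\Pj^n$ where $F_i(b,\cdot)$ is singular or zero. The $F_i$ are chosen independently, and $\Delta_i$ can be made to avoid any given finite set. So any $n+1$ of the $\Delta_i$ have empty intersection.

Over $U=\Pj^n\setminus\bigcup\Delta_i$ the map $f$ is a fiber bundle whose fiber is a product $E_1\times\dots\times E_k$ of smooth cubics, and $\pi_1(f^{-1}U)$ surjects onto $\pi_1(X)$. By Zariski's theorem, $\pi_1(U)$ is generated by meridians in a general line $\ell$. Over $\ell$ the $F_i$ define Lefschetz pencils with pairwise distinct critical values. In particular $f$ has local sections over $\ell$, so each meridian lifts to a loop that is contractible in $X$. Hence $\pi_1(X)$ is generated by the groups $\pi_1(E_i)$.

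Since $\Pj^2$ is simply connected, $\pi_1(E_i)$ is generated by vanishing cycles of the $i$-th pencil. Choose vanishing paths avoiding the other critical values. The other pencils have continuous sections over these paths, so the thimbles lift to $X$. The vanishing cycles are therefore contractible in $X$.
\end{proof}

\subsection{The parity of the dimension}

\begin{thm}\label{T:CY}
Let $m\ge2$. A Calabi--Yau manifold of dimension $m$ with a smooth foliation by curves exists if, and only if, $m$ is odd. In that case the foliation can be chosen not algebraically integrable.
\end{thm}

\begin{proof}
Let $\F$ be a smooth foliation by curves on a Calabi--Yau manifold $X$ of dimension $m$. Since $c_1(T_\F)=-c_1(N_\F)$, the Chern classes of $X$ are polynomials in those of $N_\F$. Bott's theorem gives $0=\chi(\Oo_X)=1+(-1)^m$.

Conversely, let $m=2n+1$ and $X=X_{n,n+1}$. By adjunction $K_X$ is trivial. In the Koszul resolution of $\Oo_X$, every term other than the two extreme ones is a sum of line bundles of degree $-j$ on $\Pj^n$ with $1\le j\le n$, and so has no cohomology. The extreme terms are the structure sheaf and the canonical bundle of the ambient space. Hence $H^i(X,\Oo_X)=0$ for $0<i<m$, and $X$ is Calabi--Yau by Lemma \ref{L:fiber}.

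For $\lambda\in(\C^*)^{n+1}$ the section $\sum\lambda_iv_i$ vanishes nowhere, since its terms are tangent to different factors and never vanish together. On a fixed general fiber of $f$, which is an abelian variety of dimension $n+1\ge2$, the $v_i$ form a basis of the constant vector fields. For very general $\lambda$ the leaves in this fiber are not compact.
\end{proof}

\subsection{Lifting singular foliations}
The manifolds $X_{1,k}$ can play the role of the abelian variety in Section \ref{SS:turb}.

\begin{prop}\label{P:lift}
Let $\mathcal H$ be a possibly singular foliation by curves on a projective manifold $Y$ of dimension $m$. Then $Y\times X_{1,m+2}$ carries a smooth foliation by curves which, outside a divisor, projects onto $\mathcal H$.
\end{prop}

\begin{proof}
Define $\mathcal H$ by a non-zero section $w$ of $M\otimes T_Y$ with $M$ very ample, allowing $w$ to vanish on a divisor. Choose general sections $s_1,\dots,s_{m+2}$ of $M$, so that at most $m$ of them vanish at any point. Let $b$ be a non-zero section of $f^*\Oo(1)$. By Lemma \ref{L:fiber}, at most $m+1$ of the products $s_iv_i$ vanish at any point. So $bw+\sum s_iv_i$ vanishes nowhere, and it defines the required foliation.
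\end{proof}

\section{Foliations on manifolds without holomorphic forms}

\subsection{The Lefschetz obstruction}
Let $X$ be a resolution of a quotient $(Y\times A)/G$ as in Section \ref{SS:turb}. Quotient singularities are rational, so
\[
\chi(\Oo_X)=\frac1{|G|}\sum_{g\in G}L(g,Y)\,L(g,A).
\]
In Section \ref{S:dense}, every element either has no fixed point on $Y$ or fixes a non-zero vector of $V$. Thus $\chi(\Oo_X)=0$, and $X$ carries a holomorphic form of odd degree. To get past this obstruction we allow a single element with non-zero Lefschetz number. Along its fixed locus the leaves will be curves of genus five.

\begin{thm}\label{T:CH}
There is a simply connected projective manifold $X$ with $\CH_0(X)=\Z$ and $H^0(X,\Omega^p_X)=0$ for all $p>0$, carrying a smooth foliation by curves which is not algebraically integrable.
\end{thm}

We make no attempt to keep the dimension of $X$ small.

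\subsection{The group}
Let $R=\mathbb F_2^5$, with coordinates indexed by $\Z/5$, and let $e=(1,1,1,1,1)$. The \emph{weight} $|\varepsilon|$ of $\varepsilon\in R$ is the number of its non-zero coordinates. Let $H\subset R$ be the subspace of vectors of even weight. The standard pairing $\langle\,,\rangle$ is non-degenerate on $H$. Let $\sigma$ be the cyclic shift of coordinates, and note that
\begin{equation}\label{E:shift}
|h|=4\quad\Longrightarrow\quad|h+\sigma h|=|h+\sigma^{-1}h|=2 .
\end{equation}

Fix distinct complex numbers $a_1,\dots,a_5$ and consider
\[
C=\Big\{\sum x_i^2=\sum a_ix_i^2=\sum a_i^2x_i^2=0\Big\}\subset\Pj^4 .
\]
This is a smooth canonically embedded curve of genus five. We fix a nowhere vanishing section $\tau$ of $\Oo_C(1)\otimes T_C$.

The group $R$ acts on $C$ and on $\Oo_C(1)$ by $x_i\mapsto(-1)^{\varepsilon_i}x_i$, and $C/R\simeq\Pj^1$. The element $e$ acts trivially on $C$, so $H$ and $R$ induce the same group of automorphisms. By the residue description of $K_C$, the characters of $R$ occurring in $H^0(C,K_C)$ are the $(-1)^{\langle u,\cdot\rangle}$ with $|u|=4$.

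At most one coordinate vanishes at a point $c\in C$, by Vandermonde's determinant. An element $\varepsilon$ fixes $c$ if and only if $\varepsilon_i$ has the same value for all $i$ with $x_i(c)\ne0$. So the elements having a fixed point are those of weight $0$, $1$, $4$ or $5$. The common value is $0$ in the first two cases and $1$ in the last two. In all four cases it equals $\sum_i\varepsilon_i\varepsilon_{i+1}$.

Let $D$ be a second copy of $C$. Let $A=E^5$, with Lie algebra $V$, and let $R$ act on $A$ by sign changes. Set $G=R\times H$, and let $g=(\varepsilon,h)$ act
\[
\text{on $C$ by }\varepsilon,\qquad\text{on $D$ by }h,\qquad\text{on $A$ by }\varepsilon+h+\sigma h .
\]
We write $\iota=(e,0)$. This element acts trivially on $C\times D$ and by $-1$ on $A$.

The subgroup acting trivially on $A$ acts freely on $C\times D$. The quotient is one of the known surfaces with $p_g=q=0$ isogenous to a product, see \cite{BC}, and our choice of action is modeled on it.

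\subsection{An auxiliary rational factor}
Define $Q:G\to\mathbb F_2$ by
\[
Q(\varepsilon,h)=\sum_i\varepsilon_i\varepsilon_{i+1}+\sum_{i<j}h_ih_j .
\]
The second sum is $0$ if $|h|\in\{0,4\}$ and $1$ if $|h|=2$. For an involution of a vector space $W$, we denote its eigenspaces by $W^\pm$.

\begin{lemma}\label{L:B}
There are a product $B$ of projective lines with an action of $G$, and a $G$-line bundle $M$ on $B$, with the following properties.
\begin{enumerate}
\item Every stabilizer has order at most two.
\item Every element of $G$ has a fixed point, and $\iota$ has finitely many.
\item If $g\ne0$ fixes $b$, then $\dim (T_bB)^-\ge\dim (T_bB)^++2$.
\item If $g$ fixes $b$, it acts on the fiber $M_b$ by $(-1)^{Q(g)}$.
\end{enumerate}
These properties persist when $M$ is tensored by a power of the very ample bundle $K_B^{-2}$.
\end{lemma}

\begin{proof}
Take one factor $\Pj^1$ for each pair $(\mu,\nu)$ of linear forms on $G$ with $\mu(\iota)=1$, and let $g$ act on it by
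\[
t\mapsto(-1)^{\mu(g)}\,t^{(-1)^{\nu(g)}}.
\]
The group of the four maps $t\mapsto\pm t^{\pm1}$ has no common fixed point. Each of its involutions has two fixed points, with derivative $-1$. This gives (2).

Given a two-dimensional subspace of $G$, choose $\mu$ non-zero on it with $\mu(\iota)=1$, and then $\nu$ independent of $\mu$ on it. The subspace has no fixed point on the corresponding factor. This gives (1).

At a fixed point, $g$ acts trivially on the tangent line of a factor exactly when $\mu(g)=\nu(g)=0$. Let $g\neq0$. For each $\mu$ this happens for at most half of the forms $\nu$. There is also a $\mu$ with $\mu(g)=\mu(\iota)=1$, and for it this never happens. This gives (3).

In other words, $g$ acts on that tangent line by $(-1)^{(\mu+\nu+\mu\nu)(g)}$. The forms $\mu$ with $\mu(\iota)=1$ span the dual of $G$, so $Q$ is a sum of functions $\mu+\nu+\mu\nu$ and of a linear form. We take for $M$ the corresponding tensor product of tangent bundles of factors, twisted by a character. Finally, stabilizers act trivially on $K_B^{-2}$.
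\end{proof}

Let $Y=B\times C$ and $K=M\boxtimes\Oo_C(1)$. When $g$ fixes a point of $Y$, the first sum in $Q$ cancels the sign by which $g$ acts on $\Oo_C(1)$. Hence
\begin{equation}\label{E:K}
\text{if $g=(\varepsilon,h)$ fixes $y\in Y$, then $g$ acts trivially on $K_y$}\iff|h|\in\{0,4\}.
\end{equation}
The condition on the right says that $h$ has a fixed point on $D$.

\subsection{The twisted vector field}
Consider the $G$-vector bundle $\mathcal E=K\otimes(T_B\oplus T_C\oplus V)$ on $Y$, and let $\Sigma=H^0(Y,\mathcal E)^G$.

The direct image of $\mathcal E$ on $B$ is the tensor product of $M$ with a vector bundle independent of $M$. Its fiber at $b$ is $H^0(\{b\}\times C,\mathcal E)$. We twist $M$ by so large a power of $K_B^{-2}$ that sections of this direct image can be prescribed arbitrarily at any $|G|$ points. Averaging over $G$, we see that the restriction
\begin{equation}\label{E:onto}
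\Sigma\longrightarrow H^0(\{b\}\times C,\mathcal E)^{G_b}
\end{equation}
is surjective for every $b\in B$.

\begin{lemma}\label{L:section}
A general element of $\Sigma$ vanishes nowhere.
\end{lemma}

\begin{proof}
Let $\rho(y)$ be the rank of the evaluation map $\Sigma\to\mathcal E_y$. If $\rho>\dim S$ on a locally closed set $S\subset Y$, then a general element of $\Sigma$ has no zero on $S$, by a dimension count. We cover $Y$ by finitely many sets of this kind and finitely many curves.

If $G_b$ is trivial, then $\rho(b,c)=\operatorname{rk}\mathcal E>\dim Y$ by \eqref{E:onto}.

Now let $g=(\varepsilon,h)\ne0$, and let $B_1$ be a component of its fixed locus in $B$, of dimension $d$. For $b\in B_1$ we have $G_b=\langle g\rangle$ and $\dim (T_bB)^+=d$. Put $\kappa_i=(-1)^{Q(g)+\varepsilon_i}$. For every $\xi\in T_bB\oplus V$ with $g\xi=\kappa_i\xi$, the sections $M_b\otimes x_i\otimes\xi$ of $\mathcal E$ on $\{b\}\times C$ are $g$-invariant. By \eqref{E:onto} they come from $\Sigma$.

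Let $C_1\subset C$ be the closed set where all the $x_i$ with $\kappa_i=-1$ vanish. On $B_1\times(C\setminus C_1)$ we have
\[
\rho\ge\dim (T_bB)^-\ge d+2,
\]
which is enough.

Suppose that $C_1$ is not empty. The element $g$ fixes the points of $B_1\times C_1$ and acts trivially on $K$ there. So $|\varepsilon|\in\{0,1,4,5\}$, and $|h|\in\{0,4\}$ by \eqref{E:K}. If $C_1=C$, then $g$ acts trivially on $C$, and the sections $M_b\otimes\tau$ are $g$-invariant as well.

Assume first that $V^+\ne0$. On $B_1\times C_1$ we have $\rho\ge d+\dim V^+\ge d+1$, which is enough when $C_1$ is finite. When $C_1=C$, the section $\tau$ improves the bound to $d+2$.

Assume finally that $V^+=0$, that is, $\varepsilon=e+h+\sigma h$. If $|h|=4$, then \eqref{E:shift} gives $|\varepsilon|=3$, which we have excluded. So $h=0$ and $g=\iota$. In this case $B_1$ is a point $b$ and $C_1=C$. By \eqref{E:onto}, the $T_C$-component of a general element of $\Sigma$ on $\{b\}\times C$ is a non-zero multiple of $\tau$, and so has no zero.
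\end{proof}

\subsection{Proof of Theorem \ref{T:CH}}
Let $Z=Y\times D\times A$, and let $X$ be a good resolution of $Z/G$.

\smallskip\noindent\emph{The foliation.}
Write a general element of $\Sigma$ as $v_Y+v_A$, with $v_Y$ a section of $K\otimes T_Y$ and $v_A$ a section of $K\otimes V$. For every $\lambda\in\C^*$ the section $v_Y+\lambda v_A$ is invariant and vanishes nowhere. It defines a $G$-invariant smooth foliation by curves $\G_\lambda$ on $Z$, whose tangent bundle is the pull-back of $K^{-1}$. If $(\varepsilon,h)$ fixes a point of $Z$, then $h$ has a fixed point on $D$. By \eqref{E:K} and Lemma \ref{L:descent}, $\G_\lambda$ induces a smooth foliation on $X$.

\smallskip\noindent\emph{A non-compact leaf.}
By \eqref{E:onto} there is a point $y\in Y$ at which neither $v_Y$ nor $dz_1(v_A)$ vanishes. Fix a point of $Z$ above $y$, and suppose that the leaf $\mathcal L$ of $\G_\lambda$ through it is compact.

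The image of $\mathcal L$ in $Y$ is the Zariski closure of the integral curve of $v_Y$ through $y$. Let $N$ be its normalization. On $N$ there is a non-zero meromorphic $1$-form $\eta$ defined by $\eta(v_Y)=dz_1(v_A)$. Neither $N$ nor $\eta$ depends on $\lambda$. The pull-back of $\lambda\eta$ by the finite map $\mathcal L\to N$ is $dz_1$. Hence $\eta$ is holomorphic, so it has a non-zero period $\varpi$, and $\lambda\varpi\in\Lambda\otimes\Q$.

This can hold for only countably many $\lambda$. For any other $\lambda$, the foliation on $X$ is not algebraically integrable.

\smallskip\noindent\emph{Simple connectedness.}
The universal covering of $Z$ is $B\times\mathbb D\times\mathbb D\times\C^5$. Let $\Pi$ be the group of lifts to $\mathbb D$ of the automorphisms of $C$ induced by $R$. It is generated by elements having a fixed point, since $C/R\simeq\Pj^1$. Consider the natural homomorphism from the group $\Gamma$ of Lemma \ref{L:pi1} to $\Pi\times\Pi$.

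If $\gamma\in\Pi$ has a fixed point, then $(\gamma,1)$ and $(1,\gamma)$ come from elements of $\Gamma$ acting linearly on $\C^5$. These elements have fixed points, by Lemma \ref{L:B}(2). The kernel of the homomorphism is generated by the lifts of $\iota$ acting trivially on both discs and by $z\mapsto-z+\ell$ on $\C^5$, with $\ell\in\Lambda^5$. These have fixed points too. So $X$ is simply connected.

\smallskip\noindent\emph{Holomorphic forms.}
A holomorphic form on $X$ pulls back to a $G$-invariant holomorphic form on $Z$. By the K\"unneth formula, the forms on $Z$ are spanned by eigenvectors whose characters, written additively, are
\begin{equation}\label{E:char}
(\varepsilon,h)\longmapsto\langle u,\varepsilon\rangle+\langle u',h\rangle+\langle u'',\varepsilon+h+\sigma h\rangle .
\end{equation}
Here $u$ has weight $4$ or $0$ according to whether the form has a factor from $C$ or not, $u'$ plays the same role for $D$, and $u''\in R$ records which $dz_i$ occur.

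If \eqref{E:char} is trivial, then $u''=u$, and $u'=u+\sigma^{-1}u$ because the pairing is non-degenerate on $H$. By \eqref{E:shift} this forces $u=u'=u''=0$. So the only invariant forms are the constants.

\smallskip\noindent\emph{Zero-cycles.}
We have $\CH_0(C)_\Q=\Q\oplus J_\Q$, where $J$ is the Jacobian of $C$. If a character $\chi$ of $R$ does not occur in $H^0(C,K_C)$, then the endomorphism $\sum\chi(\varepsilon)\varepsilon$ of $J$ has zero differential and vanishes. So only characters of weight four occur in $J_\Q$. Likewise $\CH_0(E)_\Q=\Q\oplus E_\Q$, and the sign change acts by $-1$ on $E_\Q$. Since $\CH_0(B)=\Z$, the exterior product gives an equivariant surjection
\[
\CH_0(C)_\Q\otimes\CH_0(D)_\Q\otimes\CH_0(E)_\Q^{\otimes5}\longrightarrow\CH_0(Z)_\Q .
\]
The source decomposes according to the characters \eqref{E:char}. The previous computation therefore gives $\CH_0(Z)_\Q^G=\Q$.

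The graph of $Z\dashrightarrow X$ induces a homomorphism $\CH_0(Z)\to\CH_0(X)$. Zero-cycles on a projective manifold can be moved into any dense open set, so this homomorphism is surjective and $G$-invariant. Hence $\CH_0(X)_\Q=\Q$. By Rojtman's theorem \cite{Roj}, the torsion of $\CH_0(X)$ is that of the Albanese variety of $X$, which is trivial. So $\CH_0(X)=\Z$. \qed

\subsection{Rationally connected manifolds}
The manifold just constructed is uniruled, because of the factor $B$, but it is not rationally connected. Indeed, it dominates $(C\times D\times A)/G$. Every non-zero element of $G$ has at least two eigenvalues $-1$ at each of its fixed points in $C\times D\times A$. By the Reid--Tai criterion this quotient has canonical singularities, and so it has Kodaira dimension two.

We close by showing that, in low dimension, the vanishing of $\chi(\Oo_X)$ in Theorem \ref{T:CY} reflects an obstruction valid whenever $-K_X$ is nef.

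\begin{prop}\label{P:nef}
Let $X$ be a projective manifold of dimension $n\le4$ with $-K_X$ nef and $\chi(\Oo_X)>0$. Then the leaves of every smooth foliation by curves $\F$ on $X$ are rational curves.
\end{prop}

\begin{proof}
If $K_\F$ is not nef, then $T_\F$ is ample on some curve. Since $\F$ is smooth, all its leaves are then rational, by the Bogomolov--McQuillan theorem in the form of \cite[Theorems 1 and 2]{KST}.

Suppose that $K_\F$ is nef. We have $\td(N_\F)=\td(X)\,(e^{K_\F}-1)/K_\F$, so Bott's theorem gives
\[
0=\chi(\Oo_X)+\sum_{k=1}^n\frac{K_\F^k\cdot\td_{n-k}(X)}{(k+1)!}.
\]
The Todd classes in the sum are among $1$, $c_1/2$, $(c_1^2+c_2)/12$ and $c_1c_2/24$. The class $c_1=-K_X$ is nef. By a theorem of Ou \cite{Ou}, this implies that $c_2$ has non-negative degree against any product of $n-2$ nef divisors. So every term of the sum is non-negative, a contradiction.
\end{proof}

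Together with Figueredo's theorem in codimension one \cite{Fig}, this proves Touzet's conjecture for all smooth foliations on rationally connected threefolds with nef anticanonical bundle.

\end{document}
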